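\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bfa}{\mathbf{a}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfi}{\mathbf{i}}
\newcommand{\bfj}{\mathbf{j}}
\newcommand{\bfw}{\mathbf{w}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
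\newcommand{\Nil}{\operatorname{Nil}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\udim}{\underline{\dim}\,}

\title{Kac's Constant Term Conjecture for Valued Quivers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Q$ be a valued quiver without loops. The number of isomorphism classes of indecomposable representations of $Q$ with a given dimension vector over a field with $q$ elements is a polynomial in $q$. We prove that its constant term is the corresponding root multiplicity of the symmetrizable Kac--Moody algebra of $Q$. This is the valued form of a conjecture of Kac, which Hausel proved for ordinary quivers. Following Rupel's work on quantum cluster characters, we count homomorphisms by Hall numbers and analyze the count with Green's formula. This expresses the counting polynomials through traces on the quantum group, and the crystal lattice evaluates these traces at $q=0$.
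\end{abstract}

\keywords{valued quiver, Kac polynomial, Hall algebra, crystal basis}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

Kac \cite{kac1} showed that the dimension vectors of the indecomposable representations of a quiver without loops are the positive roots of the associated Kac--Moody algebra. He also showed that the number $A_\bfe(q)$ of absolutely indecomposable representations of dimension vector $\bfe$ over a field with $q$ elements is a polynomial in $q$. In \cite{kac2} he conjectured that $A_\bfe(0)$ is the multiplicity of the root $\bfe$, and that $A_\bfe$ has nonnegative coefficients.

Crawley-Boevey and Van den Bergh \cite{cbvdb} proved both statements for indivisible $\bfe$. Hausel \cite{hausel} proved the first in general by counting points of Nakajima quiver varieties, and the second is due to Hausel, Letellier and Rodriguez-Villegas \cite{hlrv}. The constant term theorem has since been extended to quivers with loops \cite{bsv} and refined through cohomological Hall algebras \cite{dhs}. All of this work concerns symmetric Cartan matrices.

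To reach every symmetrizable Cartan matrix one replaces quivers by valued quivers, or species, as Dlab and Ringel did in finite and tame type \cite{dr}. Over finite fields, Kac's description of the dimension vectors remains true by work of Deng and Xiao \cite{dx} and of Hubery \cite{hubery}. The numbers $I_\bfe(q)$ of indecomposable representations and $M_\bfe(q)$ of all representations, counted up to isomorphism, are again polynomials \cite{hua2,hubery,dd}. Here one counts all indecomposables, since even a simple representation need not be absolutely indecomposable. The valued form of Kac's first conjecture arose in this circle of papers: is $I_\bfe(0)$ the multiplicity of $\bfe$? We know of no earlier proof covering non-symmetric Cartan matrices of indefinite type.

We fix some notation; details are in Section~\ref{sec:valued}. A valued quiver $Q$ has vertices $1,\ldots,n$, valuations $d_i$, and a symmetric form on $\ZZ^n=\bigoplus\ZZ\alpha_i$ with $(\alpha_i,\alpha_i)=2d_i$. Let $\fg$ be the Kac--Moody algebra with Cartan matrix $c_{ij}=(\alpha_i,\alpha_j)/d_i$. Our main result answers the question.

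\begin{theorem}\label{th:main}
Let $Q$ be a valued quiver without loops. For every nonzero dimension vector $\bfe$,
\[I_\bfe(0)=\dim\fg_\bfe.\]
Equivalently, $M_\bfe(0)$ is the value at $\bfe$ of the Kostant partition function of $\fg$.
\end{theorem}

For an ordinary quiver $I_\bfe(0)=A_\bfe(0)$, so we also obtain a proof of Hausel's theorem which uses no geometry. Kac's second conjecture does not survive in the valued setting; see Remark~\ref{rem:example}.

Our method is taken from Rupel \cite{rupel}, who proved that point counts of Grassmannians of rigid valued representations give the non-initial variables of an acyclic quantum cluster algebra. He expresses numbers of homomorphisms through Hall numbers, and uses Green's formula to turn such counts into identities in a quantum algebra. Comparison with the same algebra at a generic parameter then gives information about counting polynomials. We apply these steps to the matrix
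\[\big(|\Hom(V,W)|/|\Aut V|\big)_{V,W},\]
indexed by all isomorphism classes of a given dimension vector. This matrix turns out to be a product of $n$ operators, one for each vertex, and these operators make sense on the quantum group.

To state the result, let $U$ be the negative half of the quantum group of $\fg$ over $\QQ(v)$. Let $f_i$ denote both its generators and left multiplication by them, and let $\partial_i$ be Kashiwara's derivations (Section~\ref{sec:crystal}). Put $q_i=v^{2d_i}$ and
\begin{equation}\label{eq:theta_i}
\Theta_i=\sum_{a\ge0}\frac{f_i^a\,\partial_i^a}{(q_i-1)^a\,([a]_{q_i}!)^2}.
\end{equation}
For $\bfw\in\ZZ_{\ge0}^n$ define the following sum over $n$-tuples of partitions:
\begin{equation}\label{eq:P}
P_\bfw(x;q)=\sum_{\lambda^1,\ldots,\lambda^n}\ \prod_{i<j}q^{-(\alpha_i,\alpha_j)(\lambda^i|\lambda^j)}\prod_{i=1}^n\frac{q^{d_iw_i\ell(\lambda^i)}\,x_i^{|\lambda^i|}}{a_{\lambda^i}(q^{d_i})}.
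\end{equation}
The series $P=P_0$ is Hua's series \cite{hua1,hua2}. The series attached to $Q$ and its scalar extensions determine all the $I_\bfe$ and $M_\bfe$ (Lemma~\ref{lem:primary}).

\begin{theorem}\label{th:trace}
For every symmetrizable Cartan matrix we have
\begin{equation}\label{eq:trace}
P(x;v^2)\cdot\ch U=\sum_\bfe\Tr\big(\Theta_1\cdots\Theta_n\,\big|\,U_\bfe\big)\,x^\bfe.
\end{equation}
Each trace with $\bfe\ne0$ is regular at $v=0$ and vanishes there. Hence the coefficients of $P$ are regular at $q=0$, and
\[P(x;0)=\prod_{\bfe>0}(1-x^\bfe)^{\dim\fg_\bfe}.\]
\end{theorem}

The individual terms of \eqref{eq:P} may have poles at $q=0$, so even regularity depends on cancellation. As a consequence we extend the character formula of \cite{hausel} to all symmetrizable types.

\begin{corollary}\label{cor:character}
Let $L(w)$ be the irreducible $\fg$-module of highest weight $w$, where $w(\alpha_i^\vee)=w_i\ge0$. The coefficients of $P_\bfw$ are regular at $q=0$, and
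\[P_\bfw(x;0)/P(x;0)=\sum_\bfe\dim L(w)_{w-\bfe}\,x^\bfe.\]
\end{corollary}

Section~\ref{sec:valued} recalls valued quivers and relates Hua's series to counts of endomorphisms. Section~\ref{sec:crystal} studies the operators $\Theta_i$ on the crystal lattice. In Section~\ref{sec:hom} we factor the matrix of homomorphism counts and compute its trace. Section~\ref{sec:constant} completes the proofs.

\subsection{Notation}
Bold letters denote elements of $\ZZ^n$, and $x^\bfe=\prod x_i^{e_i}$. For a graded vector space $Y$ we write $\ch Y=\sum\dim Y_\bfe\,x^\bfe$. We put $[a]_t=1+t+\cdots+t^{a-1}$ and $[a]_t!=[1]_t\cdots[a]_t$. A partition $\lambda$ has size $|\lambda|$, length $\ell(\lambda)$, and $m_k(\lambda)$ parts equal to $k$. Finally
\[(\lambda|\mu)=\sum_{k,l}\min(\lambda_k,\mu_l),\qquad a_\lambda(t)=t^{(\lambda|\lambda)}\prod_{k\ge1}\prod_{l=1}^{m_k(\lambda)}(1-t^{-l}).\]

\section{Acknowledgements}

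Several ingredients are borrowed. Lemma~\ref{lem:hom} is the device used by Rupel \cite{rupel}, who follows an unpublished preprint of Hubery. Lemmas~\ref{lem:hua} and~\ref{lem:primary} are the standard counting arguments of Kac and Hua, included for completeness. Proposition~\ref{prop:free} is an instance of Kashiwara's theory of modules over the $q$-boson algebra \cite{kashiwara}. That Kac's conjecture is tied to the difference between the Hall algebra and the quantum group was discovered by Sevenhant and Van den Bergh \cite{svdb}. The factorization in Theorem~\ref{th:factor}, the trace formula, and its evaluation on the crystal lattice are, as far as we know, new.

\section{Valued Quiver Representations}\label{sec:valued}

Let $\FF$ be a finite field with $q$ elements, and let $\FF_k\subset\overline\FF$ be its extension of degree $k$. We present valued quivers by folding, as in \cite{dd}, because this makes extension of scalars transparent.

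A \emph{valued quiver without loops} is a pair $Q=(\Gamma,\sigma)$, where $\Gamma$ is a finite quiver and $\sigma$ is an automorphism of $\Gamma$ such that no arrow joins two vertices of the same orbit. Label the vertex orbits $1,\ldots,n$. Let $d_i$ be the size of orbit $i$, and let $n_{ij}$ be the number of arrows from orbit $i$ to orbit $j$. Both $d_i$ and $d_j$ divide $n_{ij}$.

Let $H_\FF(Q)$ be the $\FF$-algebra of fixed points of the map $\sum c_pp\mapsto\sum c_p^q\,\sigma(p)$ on the path algebra $\overline\FF\Gamma$. It is the tensor algebra over $\prod\FF_{d_i}$ of a bimodule $\bigoplus N_{ij}$ with $\dim_\FF N_{ij}=n_{ij}$. A \emph{representation} of $Q$ is a finite-dimensional module over this algebra. Thus it consists of $\FF_{d_i}$-vector spaces $V_i$ and $\FF_{d_j}$-linear maps $V_i\otimes_{\FF_{d_i}}N_{ij}\to V_j$. Its dimension vector is $\udim V=\sum(\dim_{\FF_{d_i}}V_i)\alpha_i$. We write $a_V=|\Aut V|$, and sums over representations always run over isomorphism classes.

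Every finite-dimensional hereditary $\FF$-algebra is Morita equivalent to some $H_\FF(Q)$ \cite{dd}. The valued quivers of \cite{rupel} arise by replacing each arrow $i\to j$ with an orbit of $\operatorname{lcm}(d_i,d_j)$ arrows.

The category of representations is hereditary, and its Euler form $\dim_\FF\Hom-\dim_\FF\Ext^1$ is given by
\[\langle\alpha_i,\alpha_j\rangle=\delta_{ij}d_i-n_{ij}.\]
Its symmetrization is the form $(\cdot,\cdot)$ of the introduction. Every symmetrizable Cartan matrix, with any positive integral symmetrizer $(d_i)$, comes from a valued quiver with $n_{ij}=0$ for $i\ge j$. Indeed, $-d_ic_{ij}$ is a multiple of $\operatorname{lcm}(d_i,d_j)$.

For $r\ge1$ put $Q^{(r)}=(\Gamma,\sigma^r)$. This is again a valued quiver without loops, and
\[H_\FF(Q)\otimes_\FF\FF_r=H_{\FF_r}(Q^{(r)}).\]
If a vertex $i'$ of $Q^{(r)}$ lies over the vertex $i$ of $Q$, then restriction of scalars sends $\alpha_{i'}$ to $\frac{r}{\gcd(r,d_i)}\alpha_i$. Let $P^{(r)}(x;q)$ be Hua's series of $Q^{(r)}$, evaluated at $q^r$ and at $x_{i'}=x_i^{r/\gcd(r,d_i)}$.

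\subsection{Counting Endomorphisms}

Put $M(x;q)=\sum_Vx^{\udim V}=\sum_\bfe M_\bfe(q)x^\bfe$. By the Krull--Schmidt theorem,
\begin{equation}\label{eq:KS}
M(x;q)=\prod_{\bfe>0}(1-x^\bfe)^{-I_\bfe(q)}.
\end{equation}
We will use the following consequence of the orbit-stabilizer formula. If $S(V)\subset\End V$ is defined by a condition invariant under isomorphism, then $\sum_V|S(V)|/a_V$ is the sum of $1/|\Aut(V,\theta)|$ over isomorphism classes of pairs $(V,\theta)$ with $\theta\in S(V)$. Let $\Nil V$ be the set of nilpotent endomorphisms of $V$.

\begin{lemma}\label{lem:hua}
For every finite field $\FF$ we have $\sum_V\frac{|\Nil V|}{a_V}x^{\udim V}=P(x;q)$.
\end{lemma}
\begin{proof}
A nilpotent endomorphism makes each $V_i$ a nilpotent $\FF_{d_i}[t]$-module, say of type $\lambda^i$, and makes the structure maps $t$-linear. The module $V_i$ has $a_{\lambda^i}(q^{d_i})$ automorphisms. The $\FF_{d_j}[t]$-module $V_i\otimes N_{ij}$ is a sum of $n_{ij}/d_j$ modules of type $\lambda^i$. It therefore admits $q^{n_{ij}(\lambda^i|\lambda^j)}$ homomorphisms to $V_j$. Now use $n_{ij}+n_{ji}=-(\alpha_i,\alpha_j)$ for $i\ne j$.
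\end{proof}

Let $\varphi_r(q)$ be the number of monic irreducible polynomials of degree $r$ in $\FF[t]$, other than $t$. Then $\varphi_1(q)=q-1$, and $\varphi_r(q)=\frac1r\sum_{s|r}\mu(s)q^{r/s}$ for $r\ge2$. In particular,
\begin{equation}\label{eq:phi}
\varphi_1(0)=-1,\qquad\varphi_r(0)=0\quad(r\ge2).
\end{equation}

\begin{lemma}\label{lem:primary}
For every finite field $\FF$ we have
\begin{align}
\label{eq:end}\sum_V\frac{|\End V|}{a_V}x^{\udim V}&=P(x;q)\,M(x;q),\\
\label{eq:M}M(x;q)&=\prod_{r\ge1}P^{(r)}(x;q)^{\varphi_r(q)}.
\end{align}
Consequently $M_\bfe$ and $I_\bfe$ are polynomials in $q$ with rational coefficients.
\end{lemma}
\begin{proof}
The series $M$ is the weighted count of pairs $(V,\theta)$ with $\theta\in\Aut V$. By Fitting's lemma, every pair $(V,\theta)$ is canonically the direct sum of a nilpotent pair and an invertible pair. This gives \eqref{eq:end}.

An invertible pair is in turn canonically the direct sum of its $p$-primary parts, where $p\ne t$ runs over the monic irreducible polynomials. If $\deg p=r$, the completion of $\FF[t]$ at $p$ is isomorphic to $\FF_r[[u]]$. So $p$-primary pairs are the same as nilpotent pairs for $H_\FF(Q)\otimes\FF_r$. By Lemma~\ref{lem:hua} their weighted count is $P^{(r)}$, which proves \eqref{eq:M}.

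Only finitely many $r$ contribute to each coefficient of \eqref{eq:M}. Writing the right side as $\exp\sum_r\varphi_r\log P^{(r)}$, we see that $M_\bfe$ is given by an element of $\QQ(q)$. A rational function with integer values at all prime powers is a polynomial. The claim for $I_\bfe$ follows from \eqref{eq:KS}.
\end{proof}

\section{Quantum Groups and Crystal Lattices}\label{sec:crystal}

Let $U$ be the $\QQ(v)$-algebra generated by $f_1,\ldots,f_n$ subject to the quantum Serre relations, with parameter $v^{d_i}$ at vertex $i$. We grade it by $\deg f_i=\alpha_i$, and write $f_i^{(m)}$ for the usual divided powers. By \cite[Theorem 33.1.3]{lusztig} and the Poincar\'e--Birkhoff--Witt theorem,
\begin{equation}\label{eq:chU}
\ch U=\prod_{\bfe>0}(1-x^\bfe)^{-\dim\fg_\bfe}.
\end{equation}
Let $R\subset\QQ(v)$ be the ring of functions regular at $v=0$. We need the following results from \cite[\S3 and Theorem 4]{kashiwara}, where $\partial_i$ is denoted $e_i'$.

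\begin{theorem}[Kashiwara]\label{th:kashiwara}\mbox{}
\begin{enumerate}
\item There are unique linear operators $\partial_i$ on $U$ satisfying
\begin{equation}\label{eq:boson}
\partial_i1=0,\qquad\partial_if_j=v^{-(\alpha_i,\alpha_j)}f_j\partial_i+\delta_{ij}.
\end{equation}
A homogeneous element of nonzero degree killed by every $\partial_i$ is zero.
\item For each $i$ we have $U=\bigoplus_{m\ge0}f_i^{(m)}\ker\partial_i$. For $u\in\ker\partial_i$ put $\tilde f_i(f_i^{(m)}u)=f_i^{(m+1)}u$ and $\tilde e_i(f_i^{(m)}u)=f_i^{(m-1)}u$, where $f_i^{(-1)}=0$.
\item There is a graded $R$-lattice $\cL\subset U$ stable under all $\tilde e_i$ and $\tilde f_i$, and a homogeneous basis $\cB$ of $\cL/v\cL$, with the following properties. For $b\in\cB$ and each $i$, either $\tilde e_ib=0$ or $\tilde f_i\tilde e_ib=b$. If $b$ has nonzero degree, then $\tilde e_ib\ne0$ for some $i$.
\end{enumerate}
\end{theorem}

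The operator $\Theta_i$ of \eqref{eq:theta_i} preserves degrees, and its defining sum is finite on each $U_\bfe$.

\begin{lemma}\label{lem:eigen}
The operator $\Theta_i$ acts on $f_i^{(m)}\ker\partial_i$ by the scalar $\kappa_m(q_i)$, where
\[\kappa_m(t)=\prod_{k=1}^m\frac1{1-t^{-k}}=\frac{(-1)^mt^{m(m+1)/2}}{(1-t)\cdots(1-t^m)}.\]
\end{lemma}
\begin{proof}
Write $t=q_i$ and let $\partial_iu=0$. From $\partial_if_i=t^{-1}f_i\partial_i+1$ we get $\partial_if_i^mu=t^{1-m}[m]_tf_i^{m-1}u$. Hence the $a$-th term of \eqref{eq:theta_i} multiplies $f_i^mu$ by zero if $a>m$, and otherwise by
\[\frac{t^{-am+a(a+1)/2}}{(t-1)^a[a]_t!}\binom{m}{a}_t,\qquad\text{where }\binom ma_t=\frac{[m]_t!}{[a]_t!\,[m-a]_t!}.\]
Now let $t$ be a prime power, and let $g_k=t^{k(k-1)/2}(t-1)^k[k]_t!$ be the order of $GL_k$ over the field with $t$ elements. Since $g_m=\binom ma_tt^{a(m-a)}g_ag_{m-a}$, the displayed number equals $\binom ma_t^2g_{m-a}/g_m$. Its numerator counts the $m\times m$ matrices of corank $a$. Summing over $a$ gives $t^{m^2}/g_m=\kappa_m(t)$. As this holds for all prime powers, it is an identity of rational functions.
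\end{proof}

\begin{proposition}\label{prop:vanish}
For $\bfe\ne0$ we have $\Tr(\Theta_1\cdots\Theta_n\,|\,U_\bfe)\in vR$.
\end{proposition}
\begin{proof}
The projection onto $f_i^{(m)}\ker\partial_i$ is $\tilde f_i^m\tilde e_i^m-\tilde f_i^{m+1}\tilde e_i^{m+1}$, so it preserves $\cL$. Moreover $\kappa_0=1$, and $\kappa_m(q_i)\in vR$ for $m>0$. By Lemma~\ref{lem:eigen}, $\Theta_i$ preserves $\cL$ and induces $1-\tilde f_i\tilde e_i$ on $\cL/v\cL$.

This induced operator fixes $b\in\cB$ if $\tilde e_ib=0$, and kills $b$ otherwise. Each $b$ of degree $\bfe\ne0$ is killed for at least one $i$. Thus $\Theta_1\cdots\Theta_n$ maps $\cL_\bfe$ into $v\cL_\bfe$.
\end{proof}

\section{The Hom Operator $\Theta$}\label{sec:hom}

In this section we assume that $n_{ij}=0$ for $i\ge j$. We fix the field $\FF$ and set $v=\sqrt q$, so that $q_i=q^{d_i}$.

Let $\cH$ be the real vector space with basis the isomorphism classes $[V]$, graded by dimension vector. Each $\cH_\bfe$ is finite-dimensional and $\ch\cH=M(x;q)$. We give $\cH$ the positive definite form for which the basis is orthogonal and $([V],[V])=1/a_V$.

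\begin{definition}
The \emph{Hom operator} is the degree preserving endomorphism of $\cH$ given by
\[\Theta[V]=\sum_{W:\ \udim W=\udim V}\frac{|\Hom(V,W)|}{a_V}\,[W].\]
\end{definition}

Reading off its diagonal entries and using \eqref{eq:end}, we find
\begin{equation}\label{eq:trace_H}
\sum_\bfe\Tr(\Theta\,|\,\cH_\bfe)\,x^\bfe=P(x;q)\cdot\ch\cH.
\end{equation}

\subsection{The Multiplication Theorem}

The Hall number $F_{AB}^V$ counts the subrepresentations of $V$ isomorphic to $B$ with quotient isomorphic to $A$. There are two associative products on $\cH$ \cite{ringel,green}:
\[[A]*[B]=\sum_VF_{AB}^V[V],\qquad[A][B]=v^{\langle\udim A,\udim B\rangle}[A]*[B].\]
Let $f_i$ be the class of the simple representation at $i$; the same letter denotes the operator $y\mapsto f_iy$. Let $r_i$ be the adjoint of $y\mapsto yf_i$, so that $r_i(1)=0$ and $r_i(f_j)=\delta_{ij}/(q_i-1)$. Define $\partial_i$ by
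\[\partial_i=(q_i-1)\,v^{-(\alpha_i,\bfe)}\,r_i\ :\ \cH_{\bfe+\alpha_i}\to\cH_\bfe.\]

\begin{lemma}\label{lem:boson}
The operators $f_i$ and $\partial_i$ on $\cH$ satisfy \eqref{eq:boson}.
\end{lemma}
\begin{proof}
Green's formula \cite[Theorem 1]{green} says that the adjoint $\cH\to\cH\otimes\cH$ of the second product is an algebra homomorphism. Here $\cH\otimes\cH$ carries the product
\[(y\otimes z)(y'\otimes z')=v^{(\deg z,\deg y')}yy'\otimes zz'.\]
Pairing the second tensor factor with $f_i$ gives the Leibniz rule
\[r_i(zy)=z\,r_i(y)+v^{(\alpha_i,\deg y)}r_i(z)\,y.\]
Take $z=f_j$ and multiply by $(q_i-1)v^{-(\alpha_i,\deg y+\alpha_j-\alpha_i)}$.
\end{proof}

In particular \eqref{eq:theta_i} defines operators $\Theta_i$ on $\cH$. Put $1_\bfa=\sum_{\udim A=\bfa}[A]$. Let $\Phi_\bfa$ be the operator $y\mapsto1_\bfa*y$, and let $\Psi_\bfa$ be the adjoint of $y\mapsto y*1_\bfa$. Explicitly,
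\[\Phi_\bfa[C]=\sum_{\udim A=\bfa}\sum_WF_{AC}^W\,[W],\qquad\Psi_\bfa[V]=\sum_{\udim B=\bfa}\sum_C\frac{a_C}{a_V}F_{CB}^V\,[C].\]

\begin{lemma}\label{lem:hom}
We have $\Theta=\sum_\bfa\Phi_\bfa\Psi_\bfa$.
\end{lemma}
\begin{proof}
A homomorphism $V\to W$ amounts to a subrepresentation $B\subset V$, a subrepresentation $C\subset W$, and an isomorphism $V/B\to C$. Hence
\[|\Hom(V,W)|=\sum_{A,B,C}a_C\,F_{CB}^V\,F_{AC}^W.\]
In any nonzero term, $\udim V=\udim W$ holds exactly when $\udim A=\udim B$.
\end{proof}

\begin{theorem}\label{th:factor}
The Hom operator factors as $\Theta=\Theta_1\Theta_2\cdots\Theta_n$.
\end{theorem}
\begin{proof}
Write $\Phi_i=\Phi_{\alpha_i}$ and $\Psi_i=\Psi_{\alpha_i}$. Comparing the two products on $\cH$ gives
\begin{equation}\label{eq:twists}
\Phi_i=v^{-\langle\alpha_i,\bfe\rangle}f_i:\cH_\bfe\to\cH_{\bfe+\alpha_i},\qquad
\Psi_i=v^{-\langle\bfe,\alpha_i\rangle}r_i=\frac{v^{\langle\alpha_i,\bfe\rangle}}{q_i-1}\,\partial_i:\cH_{\bfe+\alpha_i}\to\cH_\bfe.
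\end{equation}

All arrows go from smaller to larger vertices. So a representation of dimension vector $\bfa$ has exactly one filtration whose successive quotients, read from the top, have dimension vectors $a_1\alpha_1,\ldots,a_n\alpha_n$. Therefore $1_\bfa=1_{a_1\alpha_1}*\cdots*1_{a_n\alpha_n}$. Counting complete flags over $\FF_{d_i}$ gives $1_{a\alpha_i}=f_i^{*a}/[a]_{q_i}!$. It follows that
\[\Phi_\bfa=\frac{\Phi_1^{a_1}\cdots\Phi_n^{a_n}}{\prod_i[a_i]_{q_i}!},\qquad\Psi_\bfa=\frac{\Psi_1^{a_1}\cdots\Psi_n^{a_n}}{\prod_i[a_i]_{q_i}!}.\]
In the second formula the order is reversed twice, once by multiplying on the right and once by taking adjoints.

Next let $i<j$ and $y\in\cH_\bfe$. By \eqref{eq:twists} and Lemma~\ref{lem:boson},
\begin{align*}
(q_i-1)\,\Phi_j\Psi_iy&=v^{\langle\alpha_i,\bfe-\alpha_i\rangle-\langle\alpha_j,\bfe\rangle+\langle\alpha_j,\alpha_i\rangle}f_j\partial_iy,\\
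(q_i-1)\,\Psi_i\Phi_jy&=v^{\langle\alpha_i,\bfe-\alpha_i\rangle-\langle\alpha_j,\bfe\rangle-\langle\alpha_j,\alpha_i\rangle}f_j\partial_iy.
\end{align*}
Since $\langle\alpha_j,\alpha_i\rangle=0$, the operators $\Psi_i$ and $\Phi_j$ commute. In $\Phi_\bfa\Psi_\bfa$ we may thus move each $\Psi_i^{a_i}$ to the left until it meets $\Phi_i^{a_i}$. Lemma~\ref{lem:hom} becomes
\[\Theta=\sum_\bfa\frac{(\Phi_1^{a_1}\Psi_1^{a_1})\cdots(\Phi_n^{a_n}\Psi_n^{a_n})}{\prod_i([a_i]_{q_i}!)^2}.\]

Finally, $\Phi_i^a\Psi_i^a$ descends through $a$ degrees and climbs back through the same ones. The powers of $v$ in \eqref{eq:twists} therefore cancel in pairs, and $\Phi_i^a\Psi_i^a=(q_i-1)^{-a}f_i^a\partial_i^a$. Comparison with \eqref{eq:theta_i} completes the proof.
\end{proof}

\subsection{Decomposition and Specialization}

Let $\cC\subset\cH$ be the subalgebra generated by the $f_i$. It is stable under the $\partial_i$ by Lemma~\ref{lem:boson}, hence under $\Theta$ by Theorem~\ref{th:factor}. Put $\cH^0=\bigcap_i\ker\partial_i$. This is the orthogonal complement of $\sum_i\cH f_i$.

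Call $\bfi=(i_1,\ldots,i_m)$ a \emph{word of degree $\bfe$} if $\sum\alpha_{i_k}=\bfe$. We write $f_\bfi=f_{i_1}\cdots f_{i_m}$ and $\partial_\bfi=\partial_{i_1}\cdots\partial_{i_m}$. The functional $\partial_\bfi:\cH_\bfe\to\cH_0=\mathbb R$ is a nonzero multiple of $y\mapsto(y,f_\bfi)$. As the form is positive definite, these functionals separate the points of $\cC_\bfe$.

\begin{proposition}\label{prop:free}
Multiplication $\cC\otimes\cH^0\to\cH$ is an isomorphism of graded vector spaces, under which $\Theta$ corresponds to $\Theta\otimes1$.
\end{proposition}
\begin{proof}
Induction on the length of a word, using \eqref{eq:boson}, shows that $\partial_i(yh)=\partial_i(y)h$ for $y\in\cC$ and $h\in\cH^0$. So multiplication intertwines $f_i\otimes1$ with $f_i$ and $\partial_i\otimes1$ with $\partial_i$. By Theorem~\ref{th:factor} it intertwines $\Theta\otimes1$ with $\Theta$.

Suppose that $\xi=\sum_\bfe\xi_\bfe$ is a nonzero element of the kernel, where $\xi_\bfe\in\cC_\bfe\otimes\cH^0$. Choose $\bfe$ with $\xi_\bfe\ne0$ and $\sum e_i$ maximal. For a suitable word $\bfi$ of degree $\bfe$ we have $(\partial_\bfi\otimes1)\xi_\bfe=1\otimes h$ with $h\ne0$. The other components of $\xi$ are killed by $\partial_\bfi\otimes1$ for reasons of degree. Then $1\otimes h$ lies in the kernel, which is absurd. Thus the map is injective.

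Since $\cH=\cH^0\oplus\sum_i\cH f_i$, induction on the degree gives $\cH=\cH^0\cC$. Hence $\dim\cH_\bfe\le\dim(\cC\otimes\cH^0)_\bfe$, and the injective map is bijective.
\end{proof}

\begin{corollary}\label{cor:trace_C}
We have $\sum_\bfe\Tr(\Theta_1\cdots\Theta_n\,|\,\cC_\bfe)\,x^\bfe=P(x;q)\cdot\ch\cC$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop:free} and Theorem~\ref{th:factor}, equation \eqref{eq:trace_H} is the asserted identity multiplied by $\ch\cH^0$. This series has constant term $1$ and may be cancelled.
\end{proof}

It remains to compare $\cC$ with the generic algebra $U$.

\begin{lemma}\label{lem:specialize}
Fix $\bfe$. For all but finitely many $q$ we have $\dim\cC_\bfe=\dim U_\bfe$, and $\Tr(\Theta_1\cdots\Theta_n\,|\,\cC_\bfe)$ is the value of $\Tr(\Theta_1\cdots\Theta_n\,|\,U_\bfe)$ at $v=\sqrt q$.
\end{lemma}
\begin{proof}
For words $\bfi,\bfj$ of degree $\bfe$, consider the scalars
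\[G_{\bfj\bfi}=\partial_\bfj(f_\bfi),\qquad G'_{\bfj\bfi}=\partial_\bfj(\Theta_1\cdots\Theta_nf_\bfi).\]
They are computed from \eqref{eq:theta_i} and \eqref{eq:boson} alone. So their values in $\cC$ are the specializations of their values in $U$.

In both spaces the $f_\bfi$ span and the $\partial_\bfj$ separate points; for $U$ this follows from Theorem~\ref{th:kashiwara}(1) by induction. In both cases, therefore, the dimension is the rank of $G$. Choose a square submatrix $G_{JI}$ of maximal size which is invertible over $\QQ(v)$. For all but finitely many $q$ it stays invertible at $v=\sqrt q$, and then the two ranks agree. The $f_\bfi$ with $\bfi\in I$ then form a basis of each space, and in this basis $\Theta_1\cdots\Theta_n$ has the matrix $G_{JI}^{-1}G'_{JI}$.
\end{proof}

\section{Constant Terms of the Counting Polynomials}\label{sec:constant}

\begin{proof}[Proof of Theorem~\ref{th:trace}]
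Both sides of \eqref{eq:trace} depend only on the form $(\cdot,\cdot)$ and the numbering of the vertices. Realize this form by a valued quiver with $n_{ij}=0$ for $i\ge j$.

The coefficient of $x^\bfe$ on either side is a rational function of $v$ which involves finitely many degrees. By Corollary~\ref{cor:trace_C} and Lemma~\ref{lem:specialize}, the two functions agree at $v=\sqrt q$ for infinitely many $q$. Hence they are equal.

By Proposition~\ref{prop:vanish}, the right side of \eqref{eq:trace} has coefficients in $R$ and equals $1$ at $v=0$. Dividing by $\ch U$ and using \eqref{eq:chU} gives the remaining assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Here $Q$ may have any orientation, since none was assumed in Section~\ref{sec:valued}. Apply Theorem~\ref{th:trace} to the Cartan matrix of each $Q^{(r)}$. It shows that every $P^{(r)}$, and so every $\log P^{(r)}$, has coefficients regular at $q=0$. We may therefore put $q=0$ in the identity $\log M=\sum_r\varphi_r\log P^{(r)}$ of Lemma~\ref{lem:primary}. By \eqref{eq:phi} only the term $r=1$ survives, and
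\[M(x;0)=P(x;0)^{-1}=\prod_{\bfe>0}(1-x^\bfe)^{-\dim\fg_\bfe}.\]
The right side is the generating series of the Kostant partition function. The exponents in such a product are uniquely determined, so \eqref{eq:KS} gives $I_\bfe(0)=\dim\fg_\bfe$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:character}]
Adjoin a vertex $\infty$ with $d_\infty=1$ and $(\alpha_\infty,\alpha_i)=-d_iw_i$. Let $\hat\fg$ and $\hat P$ be the resulting Kac--Moody algebra and series. The part of $\hat P$ linear in $x_\infty$ comes from $\lambda^\infty=(1)$ and equals $x_\infty P_\bfw/(q-1)$. Theorem~\ref{th:trace} for $\hat\fg$ shows that $P_\bfw$ is regular at $q=0$ and that
\[P_\bfw(x;0)=P(x;0)\sum_{\bfe\in\ZZ_{\ge0}^n}\dim\hat\fg_{-\alpha_\infty-\bfe}\,x^\bfe.\]
Under the adjoint action of $\fg$, the space $\bigoplus_\bfe\hat\fg_{-\alpha_\infty-\bfe}$ is an integrable highest weight module generated by $\hat\fg_{-\alpha_\infty}$. Its highest weight takes the value $w_i$ on $\alpha_i^\vee$. Such a module is irreducible \cite[Corollary 10.4]{kacbook}, which proves the formula.
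\end{proof}

\begin{remark}
If $\sigma$ is the identity, Galois descent gives \cite{kac2}
\[I_\bfe(q)=\sum_{r|\bfe}\frac1r\sum_{s|r}\mu(s)\,A_{\bfe/r}(q^{r/s}).\]
At $q=0$ only $r=1$ contributes. So in this case Theorem~\ref{th:main} is the theorem of \cite{hausel}.
\end{remark}

\begin{remark}\label{rem:example}
Let $n=2$, $N=-(\alpha_1,\alpha_2)>0$ and $\bfe=\alpha_1+\alpha_2$. Computing in the basis $f_1f_2,\ f_2f_1$ of $U_\bfe$ gives
\[\Tr(\Theta_1\Theta_2\,|\,U_\bfe)=2+\frac1{q_1-1}+\frac1{q_2-1}+\frac{q^N}{(q_1-1)(q_2-1)}.\]
This agrees with \eqref{eq:trace} and vanishes at $q=0$.

For $(d_1,d_2,N)=(2,3,6)$, the indecomposables of dimension vector $\bfe$ correspond to the cosets of $\FF_2^\times\FF_3^\times$ in $\FF_6^\times$. Hence $I_\bfe(q)=q^2-q+1$. Its constant term is $\dim\fg_\bfe=1$, but its coefficients are not all nonnegative.
\end{remark}

Since $P$ does not depend on the numbering of the vertices, Theorem~\ref{th:trace} shows that the traces of $\Theta_1\cdots\Theta_n$ do not depend on the order of the factors. It would be interesting to prove this directly in $U$, and to describe the higher coefficients of $I_\bfe$ in terms of the canonical basis.

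\begin{thebibliography}{99}

\bibitem{bsv} T.~Bozec, O.~Schiffmann and E.~Vasserot, \emph{On the number of points of nilpotent quiver varieties over finite fields}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem{cbvdb} W.~Crawley-Boevey and M.~Van den Bergh, \emph{Absolutely indecomposable representations and Kac--Moody Lie algebras}, Invent. Math. 155 (2004).

\bibitem{dhs} B.~Davison, L.~Hennecart and S.~Schlegel Mejia, \emph{BPS algebras and generalised Kac--Moody algebras from 2-Calabi--Yau categories}, preprint, 2023.

\bibitem{dd} B.~Deng and J.~Du, \emph{Frobenius morphisms and representations of algebras}, Trans. Amer. Math. Soc. 358 (2006).

\bibitem{dx} B.~Deng and J.~Xiao, \emph{A new approach to Kac's theorem on representations of valued quivers}, Math. Z. 245 (2003).

\bibitem{dr} V.~Dlab and C.~M.~Ringel, \emph{Indecomposable representations of graphs and algebras}, Mem. Amer. Math. Soc. 173 (1976).

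\bibitem{green} J.~A.~Green, \emph{Hall algebras, hereditary algebras and quantum groups}, Invent. Math. 120 (1995).

\bibitem{hausel} T.~Hausel, \emph{Kac's conjecture from Nakajima quiver varieties}, Invent. Math. 181 (2010).

\bibitem{hlrv} T.~Hausel, E.~Letellier and F.~Rodriguez-Villegas, \emph{Positivity for Kac polynomials and DT-invariants of quivers}, Ann. of Math. 177 (2013).

\bibitem{hua1} J.~Hua, \emph{Counting representations of quivers over finite fields}, J. Algebra 226 (2000).

\bibitem{hua2} J.~Hua, \emph{Numbers of representations of valued quivers over finite fields}, preprint, Universit\"at Bielefeld, 2000.

\bibitem{hubery} A.~Hubery, \emph{Quiver representations respecting a quiver automorphism: a generalisation of a theorem of Kac}, J. London Math. Soc. 69 (2004).

\bibitem{kac1} V.~G.~Kac, \emph{Infinite root systems, representations of graphs and invariant theory}, Invent. Math. 56 (1980).

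\bibitem{kac2} V.~G.~Kac, \emph{Root systems, representations of quivers and invariant theory}, Lecture Notes in Math. 996, Springer, 1983.

\bibitem{kacbook} V.~G.~Kac, \emph{Infinite-dimensional Lie algebras}, third edition, Cambridge University Press, 1990.

\bibitem{kashiwara} M.~Kashiwara, \emph{On crystal bases of the $Q$-analogue of universal enveloping algebras}, Duke Math. J. 63 (1991).

\bibitem{lusztig} G.~Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.

\bibitem{ringel} C.~M.~Ringel, \emph{Hall algebras and quantum groups}, Invent. Math. 101 (1990).

\bibitem{rupel} D.~Rupel, \emph{Quantum cluster characters}, arXiv preprint, September 2011.

\bibitem{svdb} B.~Sevenhant and M.~Van den Bergh, \emph{A relation between a conjecture of Kac and the structure of the Hall algebra}, J. Pure Appl. Algebra 160 (2001).

\end{thebibliography}

\end{document}
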